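\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proof}{\noindent{\bf Proof:~~}}{\hspace*{\fill}$\Box$\par\medskip}

\newcommand{\FB}{\mathrm{FB}}
\newcommand{\GFT}{\mathrm{GFT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\plo}{\underline{p}}
\newcommand{\phigh}{\overline{p}}

\begin{document}
\title{(Almost) Balanced Mechanisms for Bilateral Trading\\ with Correlated Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A seller and a buyer bargain over one item, and their private values may be correlated. The known constant approximations to the first-best gains from trade assume independence. We remove this assumption without using side bets. There is a Bayesian incentive compatible mechanism with no expected deficit that obtains $1/7$ of the first best, and in which money changes hands only when the item does, at prices between the two values. We then determine, up to a constant factor, the cost of limiting the deficit ex post. If the deficit at each pair of values may be at most a $\delta$ share of the available gain, the optimal guarantee is $\Theta(1/\log(1/\delta))$. This rate is attained by a double auction that uses no information about the distribution. The constant guarantee extends to matching markets and to partnerships.
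\end{abstract}

\section{Introduction}

In bilateral trade, a seller who values an item at $s$ meets a buyer who values it at $b$. Each knows only his own value. A trade creates a gain of $b-s$, so the most that can be created in expectation is the \emph{first best} $\FB=E[(b-s)^+]$.

We ask three things of a mechanism. It should be \emph{Bayesian incentive compatible} (BIC). It should be \emph{ex-post individually rational}, in a strong sense: nothing is paid without a trade, and in a trade both the buyer's payment and the seller's receipt lie between $s$ and $b$. Finally, it should respect a \emph{budget}. We consider two budget constraints, separately and together. A mechanism \emph{breaks even} if it has no deficit in expectation over the values. It is \emph{$\delta$-balanced} if at every pair of values its deficit, averaged over its own coins, is at most $\delta(b-s)^+$.

Myerson and Satterthwaite \cite{MS83} proved that the first best is in general out of reach, and by now the size of the loss is well understood for independent values. Blumrosen and Dobzinski \cite{BD} showed that a posted price recovers $1-1/e$ of the optimal welfare $E[\max\{s,b\}]$. They also showed that posted prices recover no constant fraction of the gains from trade, the more demanding objective. Deng, Mao, Sivan and Wang \cite{DMSW} obtained the first constant fraction, $1/8.23$, with a Bayesian mechanism. Liu, Qin, Ren and Wang \cite{LQRW} proved that the optimal constant under interim individual rationality is $1/2$.

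Two people's values for the same house or the same firm are rarely independent. Dobzinski and Shaulker \cite{DS} showed that the $1-1/e$ welfare guarantee survives arbitrary correlation, and asked whether BIC mechanisms can also give a constant approximation to the gains from trade. The classical way to exploit correlation is to make the traders bet on each other's reports \cite{CM88,MR92}. Such bets need conditions on the distribution, and they can inflict very large losses on truthful traders. Our participation constraint rules them out.

\subsection{The Main Results}

The answer to the question of \cite{DS} depends on the budget constraint. It is positive if the mechanism has to break even.

\vspace{0.1in}\noindent\textbf{Theorem 1:} For every joint distribution with finite support or with a density, there is a BIC and ex-post individually rational mechanism that breaks even and obtains at least $1/7$ of the first-best gains from trade. The mechanism is also $0.03$-balanced.

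\vspace{0.1in}\noindent The constant cannot exceed $1/2$, even for independent values \cite{LQRW}. The mechanism loses a little money at some pairs of values and earns it back at others. Our second result shows that some such losses are unavoidable, and it quantifies what they buy.

\vspace{0.1in}\noindent\textbf{Theorem 2:} Let $0<\delta<1/2$ and $\gamma_\delta=1/(8\lceil\log_2(1/\delta)\rceil+22)$.
\begin{enumerate}
\item There is one $\delta$-balanced, ex-post individually rational double auction that obtains at least $\gamma_\delta\cdot\FB$ for every joint distribution and in every equilibrium.\footnote{An order in this auction consists of a limit price and a schedule of prices. Every order is weakly dominated by one whose limit is the trader's value, and we consider equilibria in such orders. The auction depends only on $\delta$.}
\item For every joint distribution with finite support or with a density, some BIC, ex-post individually rational, $\delta$-balanced mechanism obtains $\gamma_\delta\cdot\FB$ and also breaks even.
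\item There is a joint distribution for which no BIC, ex-post individually rational, $\delta$-balanced mechanism obtains more than $9\,\FB/\ln\frac{1}{2\delta}$, whether or not it breaks even.
\end{enumerate}

\noindent By the third part, mechanisms that never run a deficit guarantee no constant fraction. So in the strongly budget balanced model of \cite{DS} the answer to their question is negative. The impossibility is fragile, however: a fraction $\gamma$ of the first best needs only an $e^{-\Theta(1/\gamma)}$ share of the gain as a subsidy. Moreover, a designer who has this allowance gains only a constant factor in the worst case by learning the distribution.

The positive results come from one family of auctions. Each trader submits a schedule of prices, and the auction converts the two schedules into a lottery over posted prices. The analysis uses a single deviation, in which a trader inserts his true value at the front of his schedule. We design the payments so that, for \emph{every} pair of values and \emph{every} pair of schedules,
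\[
\text{gain}+\lambda\cdot\text{profit}+\text{marginal benefit of the two deviations}\ \geq\ \gamma\,(b-s)^+ ,
\]
where $\lambda$ is a multiplier on the budget. In equilibrium the third term has nonpositive expectation. The inequality holds pointwise, so correlation plays no role.

\subsection{From Bilateral Trade to Markets}

As in \cite{BD}, we use bilateral trade as a building block for larger problems.

\vspace{0.1in}\noindent\textbf{Theorem 3:} In matching markets with arbitrary downward-closed constraints, and in partnership dissolution with arbitrary shares, every finitely supported joint distribution admits a BIC and ex-post individually rational mechanism that breaks even and obtains $1/14$ of the first-best gains from trade.

\paragraph*{More related research.}
For independent values, the exact welfare ratio of posted prices is $0.738\ldots$ \cite{JGC,LSDLYZ}, and that of Bayesian mechanisms is determined in \cite{LQWb}. Fei \cite{Fei} improved the guarantee of \cite{DMSW} to $1/3.15$. The $1/2$ theorem has been extended to matching markets \cite{BLWZ,LQWa} and to multidimensional markets \cite{BCWWX}. The last paper allows correlation among the coordinates of one agent's type, but all of these works assume independence across agents.

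Several of our tools are borrowed. Averaging a pointwise inequality about deviations is the method of smoothness \cite{ST13}. The version with infinitesimal deviations that depend on the current action is the one that Brooks and Du \cite{BDu} use for informationally robust design. Bounding gains plus a multiple of profit, for every multiplier, is the approach of \cite{LQRW,LQWa,BCWWX}. Our auctions raise money by stepping back from the point where two schedules cross, as McAfee's trade reduction does \cite{McA92}. Treating the edges of the first-best matching one at a time follows \cite{BRTW,LQWa}, and selling a partnership one share at a time follows \cite{BD}.

\section{Model}

The values $(s,b)$ are drawn from a joint distribution $F$ on $[0,\overline a]^2$. For each pair of reports, a mechanism specifies a probability of trade $x$, a price $p_b$ that the buyer pays in case of trade, and a price $p_s$ that the seller then receives. The utilities of truthful traders, relative to not trading, and the profit of the mechanism are
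\[
U=(b-p_b)x,\qquad V=(p_s-s)x,\qquad \pi=(p_b-p_s)x=(b-s)x-U-V .
\]
We describe a mechanism by the functions $(x,U,V)$. It is \emph{ex-post individually rational} if $p_b,p_s\in[s,b]$ whenever $x>0$. Equivalently, $x=U=V=0$ when $b<s$, and $0\leq U,V\leq (b-s)x$ otherwise. It is \emph{$\delta$-balanced} if $\pi\geq-\delta(b-s)^+$. Both conditions are imposed at all pairs of reports, including those of probability zero.

A mechanism is \emph{BIC} if
\[
E[U(s,b)\mid b]\ \geq\ E[U(s,b')+(b-b')x(s,b')\mid b]\qquad\text{for all } b,b',
\]
and symmetrically for the seller. We write $\GFT=E[(b-s)x]$ and $\Pi=E[\pi]$. The mechanism \emph{breaks even} if $\Pi\geq0$.

In the body of the paper, statements that a mechanism or an equilibrium exists concern distributions with finite support. Reports then range over finite sets that contain the supports, and the incentive constraints of types with probability zero are vacuous. Appendix \ref{app:density} treats densities. Our bounds on the quality of a given equilibrium hold for every $F$.

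\begin{claim}\label{cl:mult}
Let $F$ have finite support. Let $\mathcal C$ be a compact convex set of mechanisms $(x,U,V)$ that contains the mechanism that never trades. If for every $\lambda\geq0$ some member of $\mathcal C$ satisfies $\GFT+\lambda\Pi\geq G$, then some member of $\mathcal C$ breaks even and satisfies $\GFT\geq G$.
\end{claim}
\begin{proof}
The pairs $(\GFT,\Pi)$ of members of $\mathcal C$ form a compact convex set. If it misses the quadrant $[G,\infty)\times[0,\infty)$, strict separation gives $a,a'\geq0$ with $a\,\GFT+a'\,\Pi<aG$ throughout $\mathcal C$. The mechanism that never trades shows that $a>0$. Then $\lambda=a'/a$ contradicts the assumption.
\end{proof}

The classes to which we apply this claim are polytopes, so for finite supports the best mechanism in each of them can be found by linear programming.

\section{Warm Up: Schedule Auctions}\label{sec:auctions}

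A \emph{buy order} $(b,B)$ consists of a limit $b$ and a nonincreasing schedule $B:[0,\infty)\to\mathbb R$ with $B\leq b$. A \emph{sell order} $(s,S)$ consists of a limit $s$ and a nondecreasing schedule $S\geq s$. The \emph{depths} of the two schedules at a price $z$ are the lengths
\[
\tau(z)=|\{u: B(u)>z\}|,\qquad \sigma(z)=|\{v: S(v)<z\}|,
\]
which may be infinite. We only ever integrate over $z$, so we ignore the countably many $z$ that a schedule takes on an interval. For any other $z$ we have $B(u)>z$ for $u<\tau(z)$ and $B(u)<z$ for $u>\tau(z)$, and symmetrically for $S$. We usually write $\tau,\sigma$ for $\tau(z),\sigma(z)$.

A \emph{schedule auction} has three parameters:
\begin{itemize}
\item A number $\kappa>0$.
\item Finitely many \emph{bands} $j$, each with a width $D_j>0$ and an intensity $\phi_j>0$. We put
\[
w(\tau,\sigma)=\sum_j\phi_j\min\{\tau,D_j\}\min\{\sigma,D_j\}.
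\]
\item A bounded Lipschitz \emph{rebate function} $\rho$ on $[0,\infty)^2$ that has a right derivative $\rho_1$ in its first argument.
\end{itemize}
The parameters must satisfy
\begin{equation}\label{eq:adm}
2\kappa+2\sum_j\phi_jD_j\leq1\qquad\text{and}\qquad 0\leq\rho(\tau,\sigma)\leq\kappa\tau+w(\tau,\sigma).
\end{equation}
A term with the factor $e^{-\tau-\sigma}$ is read as $0$ when either depth is infinite.

Given two orders, the auction forms a weighted collection of \emph{offers} $(p,q)$, where $p$ is a price for the buyer and $q$ is a price for the seller:
\begin{enumerate}
\item[(O1)] For each $u\geq 0$ with $B(u)\geq s$, the offer $(B(u),B(u))$, with weight $\kappa e^{-u}du$.
\item[(O2)] For each $v\geq 0$ with $S(v)\leq b$, the offer $(S(v),S(v))$, with weight $\kappa e^{-v}dv$.
\item[(O3)] For each band $j$ and each $u,v\geq0$ with $B(u)\geq S(v)$ and $B(u+D_j)<S(v+D_j)$, the offer $(B(u),S(v))$, with weight $\phi_je^{-u-v}du\,dv$.
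\end{enumerate}
Every offer satisfies $s\leq q\leq p\leq b$. In particular, there are no offers when $b<s$. The probability of trade $x$ is the total weight of the offers.

For $z\in(s,b)$, let $L_z$ be the weight of the offers with $p<z$, let $R_z$ be the weight of those with $q>z$, and let $W_z=x-L_z-R_z$ be the weight of those that straddle $z$. Define
\[
U_z=L_z+e^{-\tau-\sigma}\rho(\tau,\sigma),\qquad V_z=R_z+e^{-\tau-\sigma}\rho(\sigma,\tau),
\]
and set $U=\int_s^bU_z\,dz$ and $V=\int_s^bV_z\,dz$, with $U=V=0$ if $b<s$. In case of trade the prices are $p_b=b-U/x$ and $p_s=s+V/x$.

Note that $\int_s^bL_z\,dz$ is the weighted sum of $b-p$ over all offers. Without rebates, then, the auction is equivalent to drawing an offer and trading at its prices. The offers in (O1) and (O2) are ordinary posted prices. Those in (O3) earn a spread, which will pay for the rebates.

\begin{claim}\label{cl:basic}
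In every schedule auction $x\leq1$, $W_z\geq e^{-\tau-\sigma}w(\tau,\sigma)$ and $0\leq U_z,V_z\leq x$. Consequently both prices lie in $[s,b]$, and for $b\geq s$,
\begin{equation}\label{eq:profit}
\pi=\int_s^b(x-U_z-V_z)\,dz\ \geq\ \int_s^be^{-\tau-\sigma}\big(w(\tau,\sigma)-\rho(\tau,\sigma)-\rho(\sigma,\tau)\big)\,dz .
\end{equation}
\end{claim}
\begin{proof}
Each of (O1) and (O2) has weight at most $\kappa$. For band $j$, use the coordinates $y=u-v$ and $t=\min\{u,v\}$, which preserve area. For fixed $y$, the difference $B(u)-S(v)$ is nonincreasing in $t$. Hence the values of $t$ that give an offer form an interval of length at most $D_j$. Since $e^{-u-v}\leq e^{-|y|}$, the band has weight at most $2\phi_jD_j$. By (\ref{eq:adm}), $x\leq1$.

For the bound on $W_z$ we may assume that both depths are finite. If $(\tau-D_j)^+<u<\tau$ and $(\sigma-D_j)^+<v<\sigma$, then
\[
B(u)>z>S(v)\qquad\text{and}\qquad B(u+D_j)<z<S(v+D_j).
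\]
So $(u,v)$ gives an offer of band $j$ that straddles $z$. These pairs fill a rectangle of area $\min\{\tau,D_j\}\min\{\sigma,D_j\}$, on which $e^{-u-v}\geq e^{-\tau-\sigma}$. Summing over $j$ gives the bound.

The offers in (O1) with $u<\tau$ show that $R_z\geq\kappa(1-e^{-\tau})\geq\kappa\tau e^{-\tau}$. By (\ref{eq:adm}), $e^{-\tau-\sigma}\rho(\tau,\sigma)\leq R_z+W_z$, that is, $U_z\leq x$. The bound on $V_z$ is symmetric.
\end{proof}

\subsection{Incentives}

\begin{claim}\label{cl:limit}
Fix a sell order and a buy order $(b',B')$. A buyer with value $b$ gets at least as much utility from $(b,\min\{B',b\})$ as from $(b',B')$. If $b\geq b'$, the probability of trade is also at least as large. The symmetric statement holds for the seller.
\end{claim}
\begin{proof}
Primes mark the quantities for the order $(b',B')$, which gives the buyer utility $U'+(b-b')x'$. If $b'<s$ then $x'=U'=0$ and we are done, so let $b'\geq s$.

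Consider $z$ with $s<z<\min\{b,b'\}$. The two buy orders have the same depth at $z$, and their schedules agree wherever one of them is below $z$. Whether $(u,v)$ gives an offer in (O3) depends on the buyer's schedule only at $u$ and beyond. Also, every $S(v)<z$ is below both limits. The offers with $p<z$ are therefore the same for the two orders, and $U_z=U'_z$.

Suppose $b<b'$. Then $U'-U$ is the integral of $U'_z\leq x'$ over $(\max\{s,b\},b')$, so $U'-U\leq(b'-b)x'$.

Suppose $b\geq b'$. Then the schedule is unchanged and every old offer is still present, so $x\geq x'$. The old offers have $p\leq b'$, so $U_z\geq x'$ for $z\in(b',b)$. Hence $U\geq U'+(b-b')x'$.
\end{proof}

From now on, an \emph{equilibrium} is a Bayes-Nash equilibrium, possibly mixed, in which each trader's limit is his value. The choice of schedules is strategic, and we will not need to know how it is made. For $k\geq0$ define
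\[
H_k(\tau,\sigma)=k\big(w(\tau,\sigma)-\rho(\tau,\sigma)-\rho(\sigma,\tau)\big)+\rho_1(\tau,\sigma)+\rho_1(\sigma,\tau).
\]

\begin{proposition}\label{prop:key}
Let $\lambda\geq0$, $k=1+\lambda$ and $0\leq\gamma\leq\kappa$. Suppose that $H_k\geq0$ on $[0,\infty)^2$, and that $H_k(\tau,\sigma)\geq\gamma$ whenever $\min\{\tau,\sigma\}<1$. Then for every joint distribution, every equilibrium satisfies $\GFT+\lambda\Pi\geq\gamma\,\FB$.
\end{proposition}
\begin{proof}
For $h>0$ the buyer can \emph{pad} his schedule: he replaces $B$ by the schedule that equals $b$ on $[0,h)$ and equals $B(u-h)$ for $u\geq h$.

Fix both orders and $z\in(s,b)$. Padding increases $\tau$ by $h$. The offers with $u<h$ have $p=b>z$ and do not count in $L_z$. The other offers in (O1) and (O3) are the old ones, with their weights multiplied by $e^{-h}$. The offers in (O2) do not change, and they contribute $\kappa(1-e^{-\sigma})$ to $L_z$. The right derivative of $U_z$ with respect to $h$ at $h=0$ is therefore
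\begin{align*}
\dot U_z&=-\big(L_z-\kappa(1-e^{-\sigma})\big)+e^{-\tau-\sigma}\big(\rho_1(\tau,\sigma)-\rho(\tau,\sigma)\big)\\
&=-U_z+\kappa(1-e^{-\sigma})+e^{-\tau-\sigma}\rho_1(\tau,\sigma).
\end{align*}
In the same way, when the seller pads his schedule with $s$,
\[
\dot V_z=-V_z+\kappa(1-e^{-\tau})+e^{-\tau-\sigma}\rho_1(\sigma,\tau).
\]
Adding, and using the bound on $W_z$ from Claim \ref{cl:basic},
\begin{align}
&x+\lambda(x-U_z-V_z)+\dot U_z+\dot V_z\notag\\
&\qquad=k(x-U_z-V_z)+\kappa(2-e^{-\tau}-e^{-\sigma})+e^{-\tau-\sigma}\big(\rho_1(\tau,\sigma)+\rho_1(\sigma,\tau)\big)\notag\\
&\qquad\geq\kappa(2-e^{-\tau}-e^{-\sigma})+e^{-\tau-\sigma}H_k(\tau,\sigma).\label{eq:level}
\end{align}
If one depth is infinite, or if both are at least $1$, the first term of (\ref{eq:level}) is at least $\kappa$ and the second is nonnegative. Otherwise $H_k\geq\gamma$, and we use $2-e^{-\tau}-e^{-\sigma}\geq1-e^{-\tau-\sigma}$. In every case (\ref{eq:level}) is at least $\gamma$.

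Let $\dot U$ and $\dot V$ be the integrals of $\dot U_z$ and $\dot V_z$ over $(s,b)$, or $0$ if $b\leq s$. We have shown that for all pairs of orders
\begin{equation}\label{eq:pointwise}
(b-s)x+\lambda\pi+\dot U+\dot V\ \geq\ \gamma\,(b-s)^+ .
\end{equation}
In equilibrium, padding by $h$ does not raise a trader's expected utility. The difference quotients are uniformly bounded, since $\rho$ is bounded and Lipschitz. Letting $h\to0$ gives $E[\dot U]\leq0$ and $E[\dot V]\leq0$. Now take expectations in (\ref{eq:pointwise}).
\end{proof}

A trader needs to know only his own value and schedule in order to pad. The proposition therefore also holds when the traders observe arbitrary additional signals about each other.

\begin{claim}\label{cl:exist}
Let $F$ have finite support, let $P$ be the finite set of all possible values of the two traders, and restrict limits and schedules to take values in $P$. Then an equilibrium exists. The direct mechanism that plays it on behalf of the traders is BIC and ex-post individually rational. It is $\delta$-balanced if the auction is, and Proposition \ref{prop:key} applies to it.
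\end{claim}
\begin{proof}
Treat each type as a separate player, whose limit is his value. Up to finitely many points, a buyer's schedule is determined by the monotone vector of lengths $|\{u:B(u)\geq p\}|\in[0,\infty]$, $p\in P$. These vectors form a compact metric space, and likewise for the seller. When the vectors converge, the depths converge, and for all but finitely many $u$ the price $B(u)$ is eventually equal to its limit. By dominated convergence, $x$, $U$ and $V$ are continuous.

By Glicksberg's theorem \cite{Gli52}, a game with finitely many players, compact metric action spaces and continuous payoffs has a mixed equilibrium. By Claim \ref{cl:limit}, no type gains by using another limit, and in particular no type gains by imitating another. Individual rationality and $\delta$-balance are preserved when $(x,U,V)$ is averaged over the schedules. Finally, padding keeps a schedule within $P$.
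\end{proof}

With no bands and no rebates, (\ref{eq:level}) equals $\kappa(2-e^{-\tau}-e^{-\sigma})$. Posted prices thus already account for every $z$ at which one of the schedules is deep. It remains to reward the traders for adding depth where both schedules are shallow.

\section{A 1/7-Approximation Mechanism}\label{sec:main}

Fix $k\geq1$. Let $D=\frac{5}{4k}$, let $Y$ be an exponential random variable with rate $k$, and define
\[
m=E[\min\{Y,D\}]=\frac{1-e^{-5/4}}{k},\qquad M(t)=\frac{\min\{t,D\}}{m},\qquad r(t)=\frac{E[M(t+Y)]-1}{k}.
\]
The \emph{One-Band auction} for $k$ is the following schedule auction:
\begin{itemize}
\item \textit{Set $\kappa=1/6.92$.}
\item \textit{Use a single band, of width $D$ and intensity $\phi=\kappa/(km^2)$.}
\item \textit{Use the rebate function $\rho(\tau,\sigma)=\frac\kappa2\,r(\tau)\,(1+M(\sigma))$.}
\end{itemize}

\begin{theorem}\label{thm:oneband}
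The One-Band auction for $k=1+\lambda$ satisfies (\ref{eq:adm}) and is $\min\{0.03,1/k\}$-balanced. For every joint distribution, each of its equilibria satisfies $\GFT+\lambda\Pi\geq\FB/6.92$.
\end{theorem}
\begin{proof}
We begin with the function $r$. Let
\[
c(t)=\frac{1-e^{-k(D-t)^+}}{1-e^{-kD}}\in[0,1].
\]
Since $\min\{t+Y,D\}=\min\{t,D\}+\min\{Y,(D-t)^+\}$, we have $E[M(t+Y)]=M(t)+c(t)$. The derivative of $E[M(t+Y)]$ is $\Pr[Y<D-t]/m=k\,c(t)$. Therefore
\begin{equation}\label{eq:r}
r(0)=0,\qquad r'=c,\qquad r'-kr=1-M .
\end{equation}
As $c\leq 1$ and $c$ vanishes beyond $D$, we get $0\leq r(t)\leq\min\{t,D\}$ and $kr\leq M$. Here $w(\tau,\sigma)=\frac\kappa kM(\tau)M(\sigma)$, so
\begin{equation}\label{eq:rho}
0\leq\rho(\tau,\sigma)\leq\tfrac\kappa2\min\{\tau,D\}+\tfrac12w(\tau,\sigma).
\end{equation}
This gives the second condition in (\ref{eq:adm}). The first one holds because
\begin{equation}\label{eq:mass}
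2\kappa+2\phi D=\kappa\left(2+\frac{5/2}{(1-e^{-5/4})^2}\right)<6.92\,\kappa .
\end{equation}

By (\ref{eq:profit}) and (\ref{eq:rho}), the deficit is at most the integral over $(s,b)$ of
\[
\tfrac\kappa2\,e^{-\tau-\sigma}\big(\min\{\tau,D\}+\min\{\sigma,D\}\big).
\]
This is at most $\kappa D<1/k$. Since $te^{-t}\leq1/e$, it is also at most $\kappa/(2e)<0.03$.

Finally, (\ref{eq:r}) gives $\rho_1(\tau,\sigma)-k\rho(\tau,\sigma)=\frac\kappa2(1-M(\tau))(1+M(\sigma))$. Hence
\begin{equation}\label{eq:H}
H_k=\kappa M(\tau)M(\sigma)+\tfrac\kappa2(1-M(\tau))(1+M(\sigma))+\tfrac\kappa2(1-M(\sigma))(1+M(\tau))=\kappa,
\end{equation}
and Proposition \ref{prop:key} applies with $\gamma=\kappa$.
\end{proof}

\begin{corollary}
For every finitely supported joint distribution there is a BIC, ex-post individually rational, $0.03$-balanced mechanism that breaks even and has $\GFT\geq\FB/6.92$.
\end{corollary}
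\begin{proof}
Apply Claim \ref{cl:mult} to the class of BIC, ex-post individually rational, $0.03$-balanced mechanisms. For every $\lambda$, Theorem \ref{thm:oneband} and Claim \ref{cl:exist} supply the required member.
\end{proof}

Together with Appendix \ref{app:density}, this proves Theorem 1.

\section{Almost Balanced Auctions}\label{sec:delta}

The One-Band auction runs a deficit only where the rebates are not covered by the spread. To reduce the deficit, we narrow the band and add wider bands that return only what they collect. Fix $0<\delta\leq1$, and let $K=1/\delta$, $D=\frac{5}{4K}$ and $J=\lceil\log_2K\rceil$. The \emph{Many-Band auction} for $\delta$ is defined as follows:
\begin{itemize}
\item \textit{Set $\kappa=1/(4J+10.92)$.}
\item \textit{Take the band and the rebate function of the One-Band auction for $K$, with this value of $\kappa$.}
\item \textit{For $j=0,\ldots,J$, add a band of width $D_j=2^jD$ and intensity $\phi_j=2\kappa/D_j$, and add the term $\frac12\phi_j\min\{\tau,D_j\}\min\{\sigma,D_j\}$ to the rebate function.}
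\end{itemize}

\begin{theorem}\label{thm:manyband}
The Many-Band auction satisfies (\ref{eq:adm}) and is $\delta$-balanced. For every joint distribution and every $\lambda\in[0,K-1]$, each of its equilibria satisfies
\[
\GFT+\lambda\Pi\ \geq\ \frac{\FB}{8J+21.84}.
\]
\end{theorem}
\begin{proof}
Relations (\ref{eq:rho}), (\ref{eq:mass}) and (\ref{eq:H}) hold for every value of $\kappa$. Each new band has $2\phi_jD_j=4\kappa$, and $6.92\kappa+4\kappa(J+1)=1$. Each new term of $\rho$ is half of the corresponding term of $w$. So (\ref{eq:adm}) holds. The new terms cancel in (\ref{eq:profit}), so as before the deficit is at most $\kappa D(b-s)\leq\delta(b-s)$.

Let $k=1+\lambda\leq K$. We have $H_k=H^0_k+\sum_jG_j$, where $H^0_k$ is the contribution of the One-Band part and
\[
G_j(\tau,\sigma)=\frac{\kappa}{D_j}\Big(\min\{\sigma,D_j\}\,\one[\tau<D_j]+\min\{\tau,D_j\}\,\one[\sigma<D_j]\Big)\geq0 .
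\]
The function $H^0_k$ is affine in $k$. At $k=K$ it equals $\kappa$, by (\ref{eq:H}). At $k=0$ it is at least $\frac\kappa2(c(\tau)+c(\sigma))$, by (\ref{eq:r}). Since $c\leq1$, for all $k\in[0,K]$ we get
\[
H^0_k\ \geq\ \tfrac\kappa2\big(c(\tau)+c(\sigma)\big)\ \geq\ 0 .
\]
In particular $H_k\geq0$. We now show that $H_k\geq\kappa/2$ when $\min\{\tau,\sigma\}<1$. By symmetry assume that $\tau\leq\sigma$. There are two cases.
\begin{enumerate}
\item $\sigma\leq D/2$. The function $1-e^{-Kt}$ is concave, so $c\geq1/2$ on $[0,D/2]$. Thus $H^0_k\geq\kappa/2$.
\item $\sigma>D/2$. Since $\tau<1\leq D_J$, there is a smallest $j$ with $\tau<D_j$. If $j=0$ then $\sigma>D_j/2$ by assumption. If $j>0$ then $\sigma\geq\tau\geq D_{j-1}=D_j/2$. Either way $G_j\geq\kappa/2$.
\end{enumerate}
Proposition \ref{prop:key} with $\gamma=\kappa/2$ completes the proof.
\end{proof}

Taking $\lambda=0$ gives the first part of Theorem 2. The next corollary and Appendix \ref{app:density} give the second.

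\begin{corollary}
For every finitely supported joint distribution there is a BIC, ex-post individually rational, $\delta$-balanced mechanism that breaks even and has $\GFT\geq\FB/(8J+21.84)$.
\end{corollary}
\begin{proof}
For $1+\lambda\leq K$ use the Many-Band auction. For $1+\lambda>K$ use the One-Band auction for $1+\lambda$, which is then $\delta$-balanced. Conclude by Claims \ref{cl:exist} and \ref{cl:mult}.
\end{proof}

The logarithmic loss is necessary. The following is the third part of Theorem 2, and it is proved in Appendix \ref{app:tight}.

\begin{proposition}\label{prop:tight}
For every $0<\delta<1/2$ there is a finitely supported joint distribution for which every BIC, ex-post individually rational, $\delta$-balanced mechanism has $\GFT\leq9\,\FB/\ln\frac1{2\delta}$.
\end{proposition}

\section{From Bilateral Trade to Markets}

In a market, competition from other traders limits the prices at which a given pair can trade. We first show that the guarantee of Section \ref{sec:main} is unaffected by such limits. All distributions in this section have finite support.

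\subsection{Price Windows}

Given a window $-\infty\leq\plo\leq\phigh\leq\infty$ that contains a real number, write $s^*=\max\{s,\plo\}$ and $b^*=\min\{b,\phigh\}$.

\begin{proposition}\label{prop:window}
There is a BIC mechanism that breaks even, trades only when $s^*\leq b^*$ and only at prices in $[s^*,b^*]$, and has $\GFT\geq\frac17E\big[(b-s)\one[s^*\leq b^*]\big]$.
\end{proposition}
\begin{proof}
Fix $\lambda\geq0$. Run the One-Band auction for $1+\lambda$, with the traders required to use the limits $b^*$ and $s^*$ and with $P$ the set of all such limits. Let $U,V$ be computed for these limits. The true utilities are $U+(b-b^*)x$ and $V+(s^*-s)x$. They are continuous, so an equilibrium exists as in Claim \ref{cl:exist}.

No buyer gains by imitating another type. If $b=b^*$, this is Claim \ref{cl:limit}. If $b>b^*$, every other type has a limit of at most $b^*$. By Claim \ref{cl:limit}, raising that limit to $b^*$ lowers neither the utility of a buyer with value $b^*$ nor the probability of trade. The seller is symmetric, so the associated direct mechanism is BIC.

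Let $I=\one[s^*\leq b^*]$. When $I=1$, padding by $h$ multiplies the weight of each old offer by at least $e^{-h}$ and adds new offers of weight at least $\kappa(1-e^{-h})$. It therefore changes $x$ by at least $(1-e^{-h})(\kappa-x)$. When $I=0$ there is no trade. The equilibrium conditions give
\[
E\big[\dot U+I(b-b^*)(\kappa-x)\big]\leq0,\qquad E\big[\dot V+I(s^*-s)(\kappa-x)\big]\leq0 .
\]
Combine these with (\ref{eq:pointwise}) for the limits $s^*,b^*$, and use $b-s=(b-b^*)+(b^*-s^*)+(s^*-s)$. We get $\GFT+\lambda\Pi\geq\kappa E[(b-s)I]$. Claim \ref{cl:mult} completes the proof.
\end{proof}

\subsection{Matching Markets}

A matching market consists of a bipartite graph of buyers and sellers and a downward-closed family of feasible matchings. Each agent has one private value, and the values of all agents are drawn jointly. A trade on the edge $(i,j)$ creates the gain $b_i-s_j$. Now $\FB$ is the expected maximum total gain of a feasible matching. Ex-post individual rationality means that both prices of each executed trade lie between the values of its two parties, and that no other payments are made.

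\begin{theorem}\label{thm:market}
Every matching market has a BIC and ex-post individually rational mechanism that breaks even and has $\GFT\geq\FB/14$.
\end{theorem}
\begin{proof}
Give the edge $e=(i,j)$ the weight $b_i-s_j-\eta_e$. There are finitely many profiles of reports, so we can choose small generic $\eta_e>0$ such that at each profile the heaviest feasible matching $M^*$ is unique and maximizes the total gain. We construct the mechanism in two stages.

\vspace{0.1in}\noindent\textbf{First Stage: A Single Edge.} Fix $e=(i,j)$ and the reports $\omega$ of all other agents, and write $b=b_i$ and $s=s_j$. Let $A$ be the set of pairs $(s,b)$ for which $e\in M^*$. If $A$ is empty or $\omega$ has probability zero, we do not trade on $e$. Otherwise, take all expectations in this stage conditionally on $\omega$.

Up to a constant, the weight of a matching is $b-s$, $-s$, $b$ or $0$, according to which of $i,j$ it covers. As $A$ is nonempty, the best matching of the first kind contains $e$. Comparing it with the best matchings of the other three kinds shows that
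\[
A=\{(s,b):\ b\geq\theta_1,\ \ s\leq\theta_2,\ \ b-s\geq\theta\}
\]
for some $\theta_1\in[-\infty,\infty)$, $\theta_2\in(-\infty,\infty]$ and $\theta\in\mathbb R$. Deleting $e$ from a feasible matching leaves a feasible matching, so $\theta\geq0$.

Consider the mechanism that trades exactly on $A$, charges the buyer $\max\{\theta_1,s+\theta\}$ and pays the seller $\min\{\theta_2,b-\theta\}$. These are threshold prices, so truthful reporting is dominant, and both prices lie in $[s,b]$. If this mechanism breaks even, we use it.

Suppose it does not. Then $\theta_1\leq\theta_2+\theta$, since otherwise every trade is profitable. Also, its gains are smaller than the sum of the traders' expected utilities, and each utility is at most $b-s-\theta$ on $A$. Thus
\[
E[(b-s)\one_A]\ \leq\ 2\,E[(b-s-\theta)\one_A].
\]
Apply Proposition \ref{prop:window} to the values $(s+\theta,b)$ and the window $[\theta_1,\theta_2+\theta]$, and in each trade pay the seller $\theta$ less than the prescribed price. The traders' utilities are those of the shifted instance, and the profit can only grow. Both prices lie in $[s,b]$. The event $s^*\leq b^*$ of the proposition is exactly $A$, and the gains are at least $\frac17E[(b-s-\theta)\one_A]$.

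In both cases we have a BIC, ex-post individually rational mechanism for $(e,\omega)$ that breaks even, trades only on $A$, and has gains at least $\frac1{14}E[(b-s)\one_A]$.

\vspace{0.1in}\noindent\textbf{Second Stage: The Whole Market.} On each edge $e$, run the mechanism for $(e,\omega)$, where $\omega$ lists the reports of the agents outside $e$. Only edges of $M^*$ trade, so the outcome is feasible. An agent's utility is the sum of his utilities on his own edges. On each of these edges his report does not affect $\omega$, and truthful reporting is optimal conditionally on $\omega$. The mechanism is therefore BIC. Averaging over $\omega$ and summing over $e$ gives $\Pi\geq0$ and $\GFT\geq\FB/14$.
\end{proof}

\subsection{Dissolving Partnerships}

In the model of Cramton, Gibbons and Klemperer \cite{CGK87}, agent $i$ owns a share $r_i$ of an asset and has the value $v_i$ per unit. The first-best gains are $\FB=E[\max_iv_i-\sum_ir_iv_i]$.

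\begin{corollary}
For any shares and any finitely supported joint distribution of the partners' values, there is a BIC and ex-post individually rational mechanism that breaks even and has $\GFT\geq\FB/14$.
\end{corollary}
\begin{proof}
For each $j$, apply Theorem \ref{thm:market} to the market in which $j$ sells his share and the other partners are the buyers. Its first best is $r_jE[\max_iv_i-v_j]$, and these terms add up to $\FB$. Utilities are additive across the markets, so running all of them on the same reports preserves every required property.
\end{proof}

\section{Discussion}

A constant fraction of the gains from trade can be secured without independence and without exposing the traders to losses. What correlation does require is an intermediary who can absorb small deficits at some pairs of values. The guarantee decays only logarithmically as the allowed deficit shrinks.

We did not determine the best constant in Theorem 1, which lies between $1/7$ and $1/2$. Our existence results do not cover distributions that fail to be absolutely continuous with respect to the product of their marginals, although the equilibrium bounds do.

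Two further questions remain. The auctions of Section \ref{sec:main} depend only on the multiplier $\lambda$, but choosing the right mixture of them requires the distribution. Is there one simple auction that breaks even and obtains a constant fraction for all distributions? And does Theorem 1 extend to the multidimensional markets of \cite{BCWWX}? Our proof relies on the order of the real line.

\appendix

\section{Almost Balanced Auctions: Tightness}\label{app:tight}

\subsubsection*{Proof of Proposition \ref{prop:tight}}

Let $n=\lfloor1/\delta\rfloor$, and define the decreasing weights
\[
a_\ell=\frac{n+\ell}{\ell(\ell+1)}\quad(\ell=1,\ldots,n),\qquad a_{n+1}=0 .
\]
Their sum $Z$ is at most $2n$. The seller's value is uniform on $\{1,\ldots,N\}$, for a large $N$. The buyer's value is $b=s+\ell$, where the gap $\ell$ is independent of $s$ and has probability $a_\ell/Z$.

Fix a BIC, ex-post individually rational, $\delta$-balanced mechanism. At a pair with gap $\ell\geq0$ we have $U,V\geq0$ and $U+V\leq\ell(x+\delta)$. Let $x_\ell,U_\ell,V_\ell$ be the averages of $x,U,V$ over the $N$ pairs $(s,s+\ell)$.

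A buyer with value $b\geq3$ who reports $b-1$ gets $U(s,b-1)+x(s,b-1)$. Sum the resulting incentive constraints, weighted by the probabilities of the types. Add the nonnegative utility of the type $b=2$ on the left, and drop the nonnegative terms with gap $0$ on the right. This gives
\[
\sum_{\ell=1}^na_\ell U_\ell\ \geq\ \sum_{\ell=1}^na_{\ell+1}(U_\ell+x_\ell).
\]
Do the same for a seller with value $s<N$ who reports $s+1$. Now the right side misses the pairs in which the seller reports $1$, and at each of them $V+x\leq2n+1$. Hence
\[
\sum_{\ell=1}^na_\ell V_\ell\ \geq\ \sum_{\ell=1}^na_{\ell+1}(V_\ell+x_\ell)-\frac{2n(2n+1)}{N}.
\]
Choose $N$ so that the last fraction is at most $1/2$. Add the two inequalities, and use $a_\ell\geq a_{\ell+1}$ and $U_\ell+V_\ell\leq\ell(x_\ell+\delta)$:
\[
2\sum_\ell a_{\ell+1}x_\ell\ \leq\ \sum_\ell(a_\ell-a_{\ell+1})\,\ell\,(x_\ell+\delta)+\tfrac12 .
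\]
Since $\delta\sum_\ell\ell(a_\ell-a_{\ell+1})=\delta Z\leq2$, this rearranges to
\[
\sum_{\ell=1}^n\big((\ell+2)a_{\ell+1}-\ell a_\ell\big)x_\ell\ \leq\ \tfrac52 .
\]
For $\ell<n$ the coefficient of $x_\ell$ is exactly $\frac1{\ell+1}$. For $\ell=n$ it is $-\frac{2n}{n+1}\geq\frac1{n+1}-2$. Therefore $\sum_{\ell=1}^n\frac{x_\ell}{\ell+1}\leq\frac92$, and
\[
Z\cdot\GFT=\sum_{\ell=1}^n\frac{n+\ell}{\ell+1}\,x_\ell\leq9n,
\qquad
Z\cdot\FB=\sum_{\ell=1}^n\frac{n+\ell}{\ell+1}\geq n\ln\frac{n+2}{2}\geq n\ln\frac1{2\delta}.
\]
This proves the proposition.

The only consequence of individual rationality that we used is $U,V\geq0$. The bound therefore also covers mechanisms that make payments without trade.

\section{Distributions with a Density}\label{app:density}

We prove Theorem 1 and the second part of Theorem 2 for every $F$ that is absolutely continuous with respect to the product of its marginals. This includes every $F$ with a density. We may assume that $\FB>0$.

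\paragraph*{A random fee.}
Fix $\eta>0$ and modify any of our auctions as follows. After the orders are submitted, draw $\xi$ uniformly from $(0,\eta)$. Run the auction on $(b,B)$ and $(s+\xi,S+\xi)$, and in case of trade pay the seller $\xi$ less than the prescribed price.

The utilities are those of the shifted instance, so Claim \ref{cl:limit} still holds. Both prices stay in $[s,b]$. The gain and the profit each exceed those of the shifted instance by $\xi x$. Hence $\delta$-balance is preserved, and (\ref{eq:pointwise}) shows that every equilibrium satisfies
\begin{equation}\label{eq:fee}
\GFT+\lambda\Pi\geq\gamma\,(\FB-\eta).
\end{equation}

\paragraph*{Existence of an equilibrium.}
We use Balder's theorem \cite{Bal88}. It states that a Bayesian game with finitely many players has an equilibrium in behavioral strategies if the action spaces are compact metric, the payoffs are bounded, measurable and continuous in the actions, and the distribution of types is absolutely continuous with respect to the product of its marginals.

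Let the buyer's actions be the nonincreasing functions $B:[0,\infty)\to[0,\overline a]$, with the metric $\int e^{-u}|B(u)-B'(u)|\,du$. A buyer with value $b$ who plays $B$ submits $(b,\min\{B,b\})$. Define the seller's actions symmetrically. These spaces are compact by Helly's selection theorem, and convergence in them implies pointwise convergence at every continuity point of the limit.

To check that payoffs are continuous, fix $(s,b)$ and a convergent sequence of action pairs. The depths converge for almost every $z$. For almost every $(u,v)$, all the prices that appear in (O1)--(O3) converge. Each comparison that decides whether an offer exists has a buyer's price on one side and a seller's price plus $\xi$ on the other, so in the limit it is a tie for at most one $\xi$. Each comparison with $z$ is a tie for at most one $z$. By Fubini's theorem and dominated convergence, the payoffs, averaged over $\xi$, converge.

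So an equilibrium exists, and in it almost every type plays a best response. Define each type's belief using the density of $F$ with respect to the product of the marginals. By the measurable maximum theorem we can assign best responses to the remaining null sets of types, which changes no payoff of the other trader. By Claim \ref{cl:limit}, the associated direct mechanism is BIC.

\paragraph*{Breaking even.}
For Theorem 1 let $\gamma=1/6.92$ and $\gamma'=1/7$. For Theorem 2 let $\gamma=1/(8J+21.84)$ and $\gamma'=1/(8J+22)$. Choose $\eta$ so that $\gamma(\FB-\eta)>\gamma'\FB$. Consider the convex class of BIC, ex-post individually rational mechanisms with the required balance. For every $\lambda\geq0$ it has a member that satisfies (\ref{eq:fee}).

Suppose that no member has $\Pi\geq0$ and $\GFT\geq\gamma'\FB$. Separation in the plane gives $a,a'\geq0$, not both zero, such that $a\,\GFT+a'\,\Pi\leq a\gamma'\FB$ throughout the class. If $a>0$, this contradicts (\ref{eq:fee}) for $\lambda=a'/a$. If $a=0$, no member has positive profit. But since $\FB>0$, there are $q<p$ with $\Pr[s\leq q,\ b\geq p]>0$. Posting $p$ to the buyer and $q$ to the seller gives a member with positive profit, a contradiction.

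\end{document}
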